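\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\LL{\mathcal{L}}
\def\one{\mathbf{1}}
\def\crn{\mathrm{cr}}
\def\LP{\mathrm{LP}}
\def\IP{\mathrm{IP}}
\def\eps{\varepsilon}
\allowdisplaybreaks[1]

\title[Partitioning Random Matchings]{Partitioning Random Matchings into\\ Noncrossing Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The least number of decreasing subsequences covering a permutation is the length of its longest increasing subsequence. The analogous number for a matching is the chromatic number of its circle graph, which is NP-hard to compute. We show that for a random matching on $2n$ points it is $\sqrt{2n}+(\frac18+o(1))(2n)^{1/6}(\log n)^{2/3}$, and we find its limiting distribution. The limit is neither Tracy--Widom nor Gumbel: it is the value of a linear program on a Poisson process. We also show that almost all matchings can be colored optimally in polynomial time.
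\end{abstract}

\maketitle

\section{Introduction}

Draw a matching $M$ on $[2n]=\{1,\dots,2n\}$ as $n$ chords of a circle. Let $\crn(M)$ be the largest number of pairwise crossing chords, and let $\chi(M)$ be the least number of noncrossing sets into which the chords can be partitioned. These are the clique number and the chromatic number of the \emph{circle graph} of $M$, in which two chords are adjacent when they cross. The number $\chi(M)$ is also called the page number, or stack number, of $M$. We write $\chi_f(M)$ for the fractional chromatic number, and $M_n$ for a uniformly random matching on $[2n]$.

\begin{thm}[Baik--Rains \cite{BR}, Chen et al.\ \cite{CDDSY}]\label{t-cr}
The random variable $2(\crn(M_n)-\sqrt{2n})/(2n)^{1/6}$ converges in distribution to the GOE Tracy--Widom law.
\end{thm}

This is one of many parallels, collected and extended by Xin \cite{Xin}, between crossings of matchings and increasing subsequences of permutations. For permutations, a single statistic answers both the clique problem and the coloring problem. For matchings the two problems differ, and tableaux of bounded height describe only the first. How does $\chi(M_n)$ behave?

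To state the answer, call a finitely supported probability measure $\mu$ on $(0,\frac12)$ \emph{admissible} if $F(x)=\mu((0,x))$ satisfies, for $x,y,z\in[0,\frac12]$,
\begin{align}
F(x)+F(y)&\le F(x+y) &&\text{if } x+y\le \tfrac12,\label{e-super}\\
F(x)+F(y)+F(z)&\le 2 &&\text{if } x+y+z\le 1.\label{e-triple}
\end{align}
Let $(s_i,\xi_i)$, with $\xi_1>\xi_2>\cdots$, be the points of a Poisson process on $(0,\frac12)\times\RR$ of intensity $e^{-\xi}\,ds\,d\xi$. Put
\begin{equation}\label{e-Lambda}
\Lambda=\sup\Big\{\sum_i\mu_i\xi_i \;:\; \sum_i\mu_i\delta_{s_i}\text{ is admissible}\Big\}.
\end{equation}
Finally define $\zeta=\zeta_N$, $u_N$ and $b=b_N$ by
\begin{equation}\label{e-scales}
N^{1/3}e^{-\frac43\zeta^{3/2}}=4\pi\sqrt\zeta,\qquad
u_N=2N+\zeta N^{1/3},\qquad b_N=\frac{N^{1/3}}{2\sqrt\zeta}.
\end{equation}

\begin{thm}\label{t-main}
With $N=\sqrt{2n}$, the random variable $(2\chi(M_n)-u_N)/b_N$ converges in distribution to $\Lambda$. In particular, with probability tending to $1$,
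\begin{equation}\label{e-two-terms}
\chi(M_n)=\sqrt{2n}+\Big(\frac18+o(1)\Big)(2n)^{1/6}(\log n)^{2/3},
\end{equation}
and the fluctuations have order $n^{1/6}(\log n)^{-1/3}$.
\end{thm}

The proof identifies $\chi(M_n)$ exactly, as the value of an integer program whose dimension is bounded in probability. This gives our second result.

\begin{thm}\label{t-exact}
The difference $\chi(M_n)-\chi_f(M_n)$ is bounded in probability. Moreover, there is a deterministic polynomial time algorithm which, with probability tending to $1$, partitions $M_n$ into exactly $\chi(M_n)$ noncrossing sets.
\end{thm}

Section 2 introduces loops, which play the part of increasing subsequences in the coloring problem. It also discusses earlier work and draws some consequences of Theorem \ref{t-main}.

Section 3 is deterministic. We show that if all long loops of a matching lie in a few narrow bands, then $\chi$ is determined by the positions of the bands and the sizes of the loops. Conditions \eqref{e-super} and \eqref{e-triple} arise there from linear programming duality.

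Section 4 shows that a random matching has this form. It starts from the Bessel function determinants for the Plancherel growth process, and ends with the proofs of Theorems \ref{t-main} and \ref{t-exact}.

\section{Notations, connections, and applications}

\subsection{Notations}
A \emph{diagram} is a finite set of chords of the circle $\RR/\ZZ$ with distinct endpoints. We regard a matching as a diagram by placing $j\in[2n]$ at $j/2n$. The \emph{length} of a chord is that of its shorter arc. Two chords of length less than $\frac12$ are \emph{nested} if one of these arcs contains the other.

A \emph{lift} of a chord is a point $(x,y)\in\RR^2$ with $x<y<x+1$ whose coordinates are the two endpoints modulo $1$. The \emph{level} of a point $(x,y)$ is $y-x$. The lifts of one chord form an orbit of
$$\sigma(x,y)=(y,x+1).$$
This map replaces level $s$ by $1-s$, and $\tau=\sigma^2$ is translation by $(1,1)$. Write $P\prec P'$ if both coordinates of $P$ are smaller than those of $P'$. The map $\sigma$ preserves this order, and
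\begin{equation}\label{e-cross}
\text{two chords cross if and only if they have lifts with } P\prec P'\prec\sigma P.
\end{equation}

A \emph{loop} of size $\ell$ in a $\tau$-invariant set is a chain
$$P_1\prec P_2\prec\dots\prec P_\ell\prec\tau P_1$$
of its points. The loops of a diagram $D$ are those in its set of lifts, and $\ell(D)$ denotes their largest size. If $M$ is written as an involution in one-line notation, then $\ell(M)$ is the largest length of an increasing subsequence of a rotation of that word.

\begin{prop}\label{p-height}
{\rm(a)} Let $\mathcal P\subset\RR^2$ be a union of finitely many $\tau$-orbits, in which every loop has size at most the integer $K$. Then there is a strictly order preserving map $\phi:\mathcal P\to\ZZ$ with $\phi(\tau P)=\phi(P)+K$.

{\rm(b)} Every diagram satisfies $\chi(D)\le\lceil\ell(D)/2\rceil$.
\end{prop}

\begin{proof}
(a) We first claim that every chain $P_1\prec\dots\prec P_\ell\prec\tau^jP_1$ in $\mathcal P$ has $\ell\le jK$. The chain lies on the graph of a continuous increasing function $f$ with $f(x+j)=f(x)+j$. Let $g_1(x)\le\dots\le g_j(x)$ be the numbers $f(x+i)-i$, $0\le i<j$, in sorted order. Each $g_i$ is strictly increasing, and $g_i(x+1)=g_i(x)+1$. Hence the points of $\mathcal P$ on its graph over $[0,1)$ form a loop. These $j$ loops have total size at least $\ell$, and the claim follows.

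Choose a representative of each orbit. For representatives $P,P'$, let $j$ be least with $P\prec\tau^jP'$. We need integers satisfying $\phi(P)-\phi(P')\le jK-1$ for all such pairs. By the claim, this system of difference constraints has no negative cycle, so shortest path distances solve it.

(b) Let $K=\lceil\ell(D)/2\rceil$. A chain of lifts $P_1\prec\dots\prec P_\ell\prec\sigma^jP_1$, followed by its image under $\sigma^j$, is a chain as in the claim with $2\ell$ points. Thus $2\ell\le 2jK$. The argument for (a), with $\sigma$ in place of $\tau$, now gives a strictly order preserving $\phi$ with $\phi(\sigma P)=\phi(P)+K$. Color each chord by $\phi$ modulo $K$. By \eqref{e-cross}, crossing chords get different colors.
\end{proof}

\subsection{Connections}
The first two rows of the following table belong to the dictionary in \cite{Xin}. The last two are the subject of this paper.
$$\begin{array}{l||l}
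\textrm{Permutations} & \textrm{Matchings}\\\hline
\textrm{longest increasing subsequence} & \textrm{crossing number}\\
\textrm{Young tableaux of bounded height} & \textrm{oscillating tableaux of bounded height}\\
\textrm{partition into decreasing sequences} & \textrm{partition into noncrossing sets}\\
\textrm{one chain certifies optimality} & \textrm{typically, a few loops certify it}
\end{array}$$
The first row is enumerated on both sides by determinants of Bessel functions \cite{Gessel,CDDSY,Xin}, and has Tracy--Widom limits \cite{BDJ,BR}.

The coloring problem goes back to Even and Itai \cite{EI}, who met it in sorting with parallel stacks. Computing $\chi$ is NP-hard \cite{GJMP}, whereas $\chi_f$ is given by a linear program of polynomial size \cite{TM}. Davies \cite{Davies} proved that $\chi=O(\crn\log\crn)$, which is sharp by examples of Kostochka. With Theorem \ref{t-cr}, this places $\chi(M_n)$ between $(1-o(1))\sqrt{2n}$ and $O(\sqrt n\log n)$. We know of no earlier determination of even the first term of \eqref{e-two-terms}. For other parameters of this random graph, see \cite{Acan,DGPR}. For random permutations, the statistic $\ell$ was studied to first order in \cite{AANSS}.

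Several of our tools have precedents. Proposition \ref{p-height} is in the spirit of the shortest path coloring of proper circular arc graphs \cite{OBB} and of the cyclic min--max theorems in \cite{BT}. Conditions \eqref{e-super} and \eqref{e-triple} are a version of those for dual feasible functions in bin packing \cite{FS}. McDiarmid and M\"uller \cite{MM} determined the chromatic number of random geometric graphs through its fractional relaxation. In Section 4 we use the double sum method of Pickands \cite{Pickands}, and a resampling property of the kind exploited in \cite{CH,GH}. The powers $(\log n)^{2/3}$ and $(\log n)^{-1/3}$ also occur for the maxima of Airy processes; see \cite{BB} and the recent Gumbel limit theorem of Chen and Pu \cite{CP}.

\subsection{Applications}
Let $(s_*,\xi_*)$ be the highest point of the Poisson process with $s_*>\frac13$. The point mass at $s_*$ is admissible, so $\xi_*\le\Lambda\le\xi_1$.

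\begin{cor}\label{c-main}
\begin{enumerate}
\item The ratio of $\chi(M_n)-\crn(M_n)$ to $(2n)^{1/6}(\log n)^{2/3}$ tends to $\frac18$ in probability.
\item We have $\PP(\Lambda>r)\sim e^{-r}/6$ as $r\to\infty$, but $\Lambda$ does not have a Gumbel distribution.
\item The probability that $\chi(M_n)=\lceil\ell(M_n)/2\rceil$ tends to $\frac13$.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of (1) and (2)]
Part (1) follows from Theorems \ref{t-cr} and \ref{t-main}. For (2), note that $\PP(\xi_*\le r)=\exp(-e^{-r}/6)$. By \eqref{e-triple}, an admissible measure gives mass at most $\frac23$ to $(0,\frac13)$. So $\Lambda\le\max(\xi_*,(\xi_*+2\xi')/3)$, where $\xi'$ is the greatest height over $(0,\frac13)$. By independence,
$$\PP(\xi_*+2\xi'>3r)\le \tfrac13e^{-3r/2}\,\EE e^{\xi_*/2}=O(e^{-3r/2}).$$
This proves the tail formula. The only Gumbel law with that tail is the law of $\xi_*$, so it remains to see that $\Lambda>\xi_*$ with positive probability. This happens when $s_1\in(\frac14,\frac13)$ and $s_*>\frac38$, for then $\frac12(\delta_{s_1}+\delta_{s_*})$ is admissible.
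\end{proof}

Part (3) will be proved at the end of Section 4.

\section{Reduction to a Finite Integer Program}

Throughout this section we fix $s_1,\dots,s_k\in(0,\frac12)$ such that $1,s_1,\dots,s_k$ are linearly independent over $\QQ$. We assume that one of them, denoted $s_*$, exceeds $\frac13$.

\subsection{Patterns and Duality}
A vector $m\in\NN^k$ is a \emph{pattern} if some noncrossing diagram has exactly $m_i$ chords of length $s_i$ for each $i$. There are finitely many patterns, and decreasing a coordinate of a pattern gives a pattern. Two nested families in opposite half circles show that $2\cdot\one=(2,\dots,2)$ is a pattern. For $d\in\RR^k$ put
$$\LP(d)=\min\Big\{\sum_m z_m\;:\;\sum_m z_m m\ge d,\ z_m\ge0\Big\},$$
where $m$ ranges over patterns. Let $\IP(d)$ be the same minimum over integers $z_m$. A basic optimal solution has at most $k$ nonzero entries, so $\IP(d)\le\LP(d)+k$.

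We identify $\mu\in\RR_{\ge0}^k$ with the measure $\sum\mu_i\delta_{s_i}$, of total mass $|\mu|$. Let $\Lambda(d)$ be the maximum of $\mu\cdot d$ over admissible $\mu\in\RR_{\ge0}^k$. Call $\mu$ \emph{feasible} if $\mu\cdot m\le2$ for every pattern $m$. This forces $|\mu|\le1$.

\begin{lem}\label{l-repair}
Every admissible $\mu$ is feasible. If $\mu$ is feasible and $|\mu|=1-\eps$, then one obtains an admissible measure by deleting some mass $\delta\le2\eps$ from $\mu$ and adding mass $\eps+\delta$ at $s_*$.
\end{lem}

\begin{proof}
Let $\mu$ be admissible, and give weight $\mu_i$ to chords of length $s_i$. The short arcs of a noncrossing diagram are nested or disjoint, so they form a forest. We show by induction that the arcs contained in an open arc of length $x\le\frac12$ have total weight at most $F(x)$. If the maximal ones have lengths $t_j$, choose $x_j>t_j$ with $\sum x_j\le x$. The $j$th tree has weight at most $\mu(\{t_j\})+F(t_j)\le F(x_j)$, and \eqref{e-super} completes the step.

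In the same way, the whole diagram has weight at most $\sum F(x_j)$, where $x_j\le\frac12$ and $\sum x_j\le1$. As long as there are four or more terms, the two smallest $x_j$ can be merged by \eqref{e-super}. Then \eqref{e-triple} bounds the sum by $2$.

Now let $\mu$ be feasible, and again put $F(x)=\mu((0,x))$. An open arc of length $x$ holds a nested family of weight $F(x)$. Three disjoint arcs therefore give \eqref{e-triple}. Next, fill two adjacent arcs of lengths $x$ and $y$ in this way, surround their chords by one chord of each length $s_i\ge x+y$, and fill the opposite half circle. The weight is $F(x)+F(y)-F(x+y)+2|\mu|$. Hence
$$F(x)+F(y)\le F(x+y)+2\eps\qquad(x+y\le\tfrac12).$$

Put $\delta=\min(2\eps,1-\eps)$ and
$$G(x)=\max(F(x)-2\eps,0)+(\eps+\delta)1_{\{x>s_*\}}.$$
This is the distribution function of a probability measure of the required form. Each summand satisfies \eqref{e-super}. For \eqref{e-triple}, let $z$ be the smallest argument, so that $z<s_*$. If $G(z)=0$ there is nothing to prove. Otherwise all three values of $F$ lose $2\eps$, while at most two of them gain $\eps+\delta\le3\eps$.
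\end{proof}

\begin{prop}\label{p-dual}
Let $d\in\RR^k$ and $t\le 3d_*-2\max_i d_i$. Then
$$t+2\,\LP(d-t\one)=\Lambda(d).$$
Moreover, discarding the indices $i$ with $d_i<t$ does not change $\Lambda(d)$.
\end{prop}

\begin{proof}
By duality, the left side is the maximum of $\mu\cdot d+(1-|\mu|)t$ over feasible $\mu$. This is at least $\Lambda(d)$. Conversely, the admissible measure $\nu$ obtained from $\mu$ in Lemma \ref{l-repair} satisfies
$$\nu\cdot d\ge\mu\cdot d+\eps d_*-2\eps(\max_i d_i-d_*)\ge\mu\cdot d+\eps t.$$
For the last assertion, apply this inequality to the restriction of an admissible measure to the remaining indices.
\end{proof}

\subsection{The Exact Coloring Theorem}
For small $\eta>0$, the \emph{bands} $B_i=(s_i-\eta,s_i+\eta)$ are disjoint subsets of $(0,\frac12)$. A chord has \emph{type $i$} if its length is in $B_i$.

\begin{thm}\label{t-color}
There are $\eta_0>0$ and $C_0\ge 0$, depending only on $s_1,\dots,s_k$, with the following property. Let $\eta<\eta_0$, let $D$ be a diagram, and let $\ell_i$ be the largest size of a loop of $D$ with all levels in $B_i$. Suppose that an integer $K\ge0$ satisfies:
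\begin{enumerate}
\item[(i)] every loop of size greater than $2K$ has all its levels in one $B_i$, or all in one $1-B_i$;
\item[(ii)] for each $i$ we have $\ell_i>2K$, and some loop with levels in $B_i$ has at least $\ell_i-2K$ first coordinates, modulo $1$, in every arc of length $\eta$;
\item[(iii)] $2K+C_0\le3\ell_*-2\max_i\ell_i$.
\end{enumerate}
Then, with $\boldsymbol\ell=(\ell_1,\dots,\ell_k)$,
\begin{equation}\label{e-exact}
\tfrac12\Lambda(\boldsymbol\ell)\le\chi_f(D)\le\chi(D)=\IP(\boldsymbol\ell)\le\tfrac12\Lambda(\boldsymbol\ell)+k.
\end{equation}
\end{thm}

\begin{proof}
\emph{Lower bound.} Consider a noncrossing diagram consisting of $m_i$ chords of type $i$ for each $i$, no two of the same type being nested. We claim that $m$ is a pattern.

A forest of arcs with given lengths can be drawn exactly when the children of each arc have smaller total length than that arc, and the roots have total length less than $1$. Since $m_i\le2/s_i$, only finitely many typed forests are in question. Replacing each length by the corresponding $s_i$ preserves the inequalities up to $O(\eta)$. By linear independence, none of them can become an equality, as no arc has a child of its own type. So they remain strict if $\eta_0$ is small. This proves the claim.

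Take a loop of size $\ell_i$ in each band. Its chords are distinct and no two are nested. By the claim, every color class meets these loops in a pattern. Thus $\chi(D)\ge\IP(\boldsymbol\ell)$ and $\chi_f(D)\ge\LP(\boldsymbol\ell)$.

\emph{Upper bound.} We show that
\begin{equation}\label{e-upper}
\chi(D)\le K+\IP(\boldsymbol\ell-2K\one).
\end{equation}
Apply Proposition \ref{p-height}(a) to the lifts with levels in $B_i$. The residues of $\phi$ modulo $\ell_i$ divide the chords of type $i$ into $\ell_i$ classes, which we call \emph{nests}. Lifts with equal values of $\phi$ are incomparable. So the chords of a nest are pairwise nested, and their corresponding endpoints differ by less than $2\eta$. A loop with levels in $B_i$ meets each nest at most once.

For each pattern fix a noncrossing model diagram with the exact lengths $s_i$. For small $\eta_0$, the endpoints in each model are more than $10\eta$ apart. Take a list of $\IP(\boldsymbol\ell-2K\one)$ patterns whose sum is exactly $\boldsymbol\ell-2K\one$. Go through their models, and replace each chord of length $s_i$ by an unused nest of type $i$ containing a chord whose first endpoint is within $\eta$ of that of the model chord. This is possible by (ii), since only $\ell_i-2K$ such nests are needed in all. Each endpoint in the nest is within $4\eta$ of the corresponding model endpoint. Hence each model turns into a noncrossing subset of $D$, which receives one color.

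Only $2K$ nests of each type remain. By (i) and the symmetry $\sigma$, the uncolored chords have no loop of size greater than $2K$. Proposition \ref{p-height}(b) colors them with $K$ more colors, and \eqref{e-upper} follows.

\emph{Comparison.} Put $t=3\ell_*-2\max_i\ell_i\ge0$. Proposition \ref{p-dual} gives
$$\LP(\boldsymbol\ell)=\tfrac12\Lambda(\boldsymbol\ell)=\tfrac t2+\LP(\boldsymbol\ell-t\one).$$
So some optimal solution for $\LP(\boldsymbol\ell)$ gives weight at least $t/2$ to the pattern $2\cdot\one$. By the proximity theorem of \cite{CGST}, every optimal solution of a linear program is within a bounded distance of an optimal integer solution, if one exists, and the bound depends only on the constraint matrix. For suitable $C_0$, condition (iii) thus yields an optimal solution for $\IP(\boldsymbol\ell)$ using $2\cdot\one$ at least $K$ times. Therefore $K+\IP(\boldsymbol\ell-2K\one)\le\IP(\boldsymbol\ell)$, which completes the proof.
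\end{proof}

\section{Long Loops and Bessel Determinants}

In this section we locate the long loops of $M_n$. The result is as follows.

\begin{prop}\label{p-loops}
The matchings $M_n$ and the Poisson process $\{(s_i,\xi_i)\}$ can be coupled as follows. Fix $c\in\RR$, let $k$ be the number of $\xi_i>c$, and let $\eta>0$ be small enough that $B_1,\dots,B_k$ have disjoint closures in $(0,\frac12)$. Then, with probability tending to $1$:
\begin{enumerate}
\item[(a)] every loop of size greater than $u_N+cb$ has all its levels in one $B_i$ or one $1-B_i$, with $i\le k$;
\item[(b)] for $i\le k$, the largest loop with levels in $B_i$ has size within $\eta b$ of $u_N+\xi_ib$;
\item[(c)] for $i\le k$, some loop with levels in $B_i$ has at least $\eta N/2$ first coordinates, modulo $1$, in every arc of length $\eta$.
\end{enumerate}
\end{prop}

Here $c$ and $\eta$ may be rational-valued functions of the Poisson process, as one sees by conditioning on their values.

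We first work with a Poisson process $\Pi$ of intensity $N^2$ in the plane, where $N\to\infty$ through real values. Let $L(R)$ be the largest size of a chain of $\Pi$ in a rectangle $R$. Loops will correspond to chains in a sliding window, so we study the stationary process
$$X(y)=L\big([0,1)\times[y,y+1)\big).$$
Put
$$\LL=\log N,\qquad h=N^{-1/3}\LL^{-1/2},\qquad\omega=N^{-1/3}\LL.$$
Note that $\frac43\zeta^{3/2}\sim\LL/3$, and that $b$ has order $N^{1/3}\LL^{-1/3}$. A quantity is \emph{negligible} if it is $O(N^{-1/3-\eps})$ for some fixed $\eps>0$.

\subsection{Known Formulas and Uniform Estimates}
Let $\lambda(a)$ be the RSK shape of $\Pi\cap([0,1)\times[0,a))$. Its \emph{particles} are the integers $\lambda_i(a)-i+1$. We use three known results.

First, by \cite[Theorems 3.1 and 3.3]{BO}, the particles of $\lambda(a)$ form a determinantal process with the symmetric kernel $\sum_{j\ge0}J_{v+j}(2t)J_{w+j}(2t)$, where $t=N\sqrt a$ and $J$ is the Bessel function. Further, let $a_-<a_+$, and write $J^\pm_v=J_v(2N\sqrt{a_\pm})$ and $\gamma=\sqrt{a_-/a_+}$. The probability that $v$ is a particle of $\lambda(a_-)$ and $w$ is a particle of $\lambda(a_+)$ is
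\begin{equation}\label{e-det}
\det\begin{pmatrix}
\sum_{j\ge0}(J^-_{v+j})^2 & -\sum_{j<0}\gamma^{-j}J^-_{v+j}J^+_{w+j}\\[3pt]
\sum_{j\ge0}\gamma^{j}J^-_{v+j}J^+_{w+j} & \sum_{j\ge0}(J^+_{w+j})^2
\end{pmatrix}.
\end{equation}

Second, the uniform Airy approximation \cite[\S10.20]{NIST} gives Debye's formula: uniformly as $t$ and $(v-2t)/t^{1/3}$ tend to $+\infty$,
\begin{equation}\label{e-debye}
J_v(2t)\sim\frac{\min_{\vartheta\ge0}\exp(2t\sinh\vartheta-\vartheta v)}{\sqrt{2\pi}\,(v^2-4t^2)^{1/4}}.
\end{equation}

Third, if $R$ has area $t^2/N^2$, then \cite[Lemma 7.1]{BDJ} implies
\begin{equation}\label{e-conc}
\PP\big(|L(R)-2t|\ge z(1+t)^{1/3}\big)\le Ce^{-z/C}\qquad(t,z\ge0).
\end{equation}

For a symmetric kernel, the second factorial moment of a particle count is at most the square of its mean. Summing \eqref{e-debye} therefore gives the familiar upper tail
\begin{equation}\label{e-tail}
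\PP\big(L(R)\ge2t+zt^{1/3}\big)\sim\frac{e^{-\frac43z^{3/2}}}{16\pi z^{3/2}}\qquad(z\to\infty,\ z\le\log t).
\end{equation}
The mean number of particles above this threshold has the same asymptotics.

For a rectangle $R$ with sides $\alpha,\beta$, define its \emph{span}, \emph{excess} and \emph{defect} to be
$$\alpha+\beta,\qquad E(R)=L(R)-N(\alpha+\beta),\qquad\Delta(R)=N(\sqrt\alpha-\sqrt\beta)^2.$$
Apply \eqref{e-conc} to all rectangles in a grid of mesh $N^{-2}$, and approximate other rectangles from inside and outside. We find that, with probability $1-O(N^{-2})$,
\begin{equation}\label{e-reg}
|E(R)+\Delta(R)|\le C(1+N\sqrt{\alpha\beta})^{1/3}\LL\qquad\text{for all }R\subset[-4,4]^2.
\end{equation}

\begin{lem}\label{l-reg}
Assume \eqref{e-reg}.

{\rm(a)} If $|y|\le2$, a chain of size at least $2N$ in $[0,1)\times[y,y+1)$ has all its levels within $\omega$ of $y$. It has at least $2N|I|-o(N)$ first coordinates in every interval $I\subset[0,1)$.

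{\rm(b)} Let $R\subset[-3,3]^2$ have span at least $\frac12$ and $E(R)\ge0$. Move its corners by at most $gN^{-1/3}$, where $\LL^{-3}\le g\le1$. Then the excess decreases by at most $O(g^{2/5}\LL^{4/5}N^{1/3})$.
\end{lem}

\begin{proof}
In either case draw a monotone curve from corner to corner through the chain, which in (b) is a longest one. Cut the curve into a bounded number of pieces, spanning rectangles $R_i$. Then $\sum E(R_i)\ge0$, so \eqref{e-reg} gives
\begin{equation}\label{e-defect}
\Delta(R_i)=O(N^{1/3}\LL).
\end{equation}
Thus the sides of $R_i$ differ by $O(N^{-1/3}\LL^{1/2})$. This proves the first part of (a). The second follows by applying the upper bound in \eqref{e-reg} to the two pieces outside $I$.

For (b) take three pieces, the first and last of span $\delta=g^{6/5}\LL^{-3/5}$. Their sides are at least $\delta/4$. Moving the outer corner of such a piece changes $\sqrt\Delta$ by $O(N^{1/6}g\delta^{-1/2})$. By \eqref{e-reg} and \eqref{e-defect}, its excess changes by
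$$N^{1/3}\,O\big(g\sqrt{\LL/\delta}+g^2/\delta+\delta^{1/3}\LL\big)=O(g^{2/5}\LL^{4/5}N^{1/3}).$$
Concatenating longest chains in the three new rectangles proves (b).
\end{proof}

We use (b) for $g=2\LL^{-1/2}$, when the loss is $o(\zeta N^{1/3})$, and for $g=\LL^{-3}$, when it is $o(b)$.

Fix $\kappa>0$ and a square in $[-2,2]^2$ of side $\varrho\in\{\frac13,1\}$. Let $\mathcal U(\kappa)$ be the event that some rectangle, with corners within $N^{-1/3}\LL^3$ of those of the square, has excess at least $\kappa\zeta N^{1/3}$. Lemma \ref{l-reg}(b) reduces this to $\LL^{O(1)}$ rectangles on a grid of mesh $N^{-1/3}\LL^{-3}$. So \eqref{e-tail} gives
\begin{equation}\label{e-crude}
\PP(\mathcal U(\kappa))\le N^{-\kappa^{3/2}/(3\sqrt\varrho)+o(1)}+O(N^{-2}).
\end{equation}
Unless stated otherwise, the square is $[0,1]^2$. Then $\mathcal U(\kappa)$ has negligible probability for $\kappa>1$.

The van den Berg--Kesten inequality for Poisson processes \cite{vdB} says that an increasing event occurs on two disjoint sets of points with probability at most the square of its probability. Since $2(0.7)^{3/2}>1$, we obtain:
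\begin{equation}\label{e-BK}
\text{the probability that two disjoint chains each realize $\mathcal U(0.7)$ is negligible.}
\end{equation}

\subsection{A Two-Time Formula}
Fix $c\in\RR$ and let $u=\lceil u_N+cb\rceil$. Define $\theta>0$, $r_\pm$ and $p$ by
$$u=2N\cosh(\theta/2),\qquad r_\pm=Ne^{\pm\theta/2},\qquad p=\frac{J_u(2N)^2}{(1-e^{-\theta})^2}.$$
From \eqref{e-scales} and \eqref{e-debye} we get
\begin{equation}\label{e-p}
\theta\sim1/b,\qquad pN\theta^2\to e^{-c},\qquad N\theta^2h\asymp\LL^{1/6}.
\end{equation}

Let $0<y\le N^{-1/3}$ and $a_\pm=1\pm y$. We compare the first row $\lambda_1$ on $[a_-,a_+]$ with the following infinite measure $Q$ on nondecreasing paths $z$.
\begin{itemize}
\item The value $z(1)\in\ZZ$ satisfies $Q(z(1)\ge j)=pe^{-\theta(j-u)}$.
\item Given $z(1)$, the increments $z(1+x)-z(1)$ and $z(1)-z(1-x)$ are independent Poisson processes in $x$, of rates $r_-$ and $r_+$ respectively.
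\end{itemize}
Given the endpoints $(z(a_-),z(a_+))=(v,w)$, the jump times are independent and uniform in $[a_-,a_+]$. We call such a path a \emph{free bridge}. By the binomial theorem, the endpoints have mass
$$q(v,w)=\frac{J_u(2N)^2}{1-e^{-\theta}}\,e^{-\theta(\frac{v+w}2-u)-y(r_++r_-)}\,\frac{(2Ny)^{w-v}}{(w-v)!},$$
which is read as $0$ if $w<v$. Define
\begin{align*}
H&=\{(v,w):\ \min(v+Ny,\,w-Ny)\ge2N+0.95\,\zeta N^{1/3}\},\\
H_0&=\{(v,w):\ \max(|v+Ny-u|,\,|w-Ny-u|)\le b\LL^{1/4}\}\subset H.
\end{align*}

\begin{lem}\label{l-two}
Uniformly in $y$, the law of $(\lambda_1(a_-),\lambda_1(a_+))$ restricted to $H$ differs by a negligible amount, in total variation, from a measure $\tilde q\le2q$. If $y\le2h$, then $\tilde q\sim q$ uniformly on $H_0$.
\end{lem}

\begin{proof}
Let $n_\pm$ count the particles of $\lambda(a_\pm)$ at or above the thresholds defining $H$. Their means are $O(N^{-0.3})$, because $(0.95)^{3/2}>0.9$. On $H$, the measure \eqref{e-det} exceeds the law in question by total mass
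$$\EE\big(n_-n_+-1_{\{n_-n_+\ge1\}}\big)\le\EE\,n_-(n_--1)+\EE\,n_+(n_+-1)=O(N^{-0.6}).$$

The generating function $\sum_v a^{v/2}J_v(2N\sqrt a)\,x^v=e^{Nax-N/x}$ gives
$$\sum_{j\in\ZZ}\gamma^{-j}J^-_{v+j}J^+_{w+j}=a_-^{v/2}a_+^{-w/2}\frac{(2Ny)^{w-v}}{(w-v)!}.$$
Use this to eliminate the sum over $j<0$ in \eqref{e-det}. The result is
$$\tilde q(v,w):=\frac{(2Ny)^{w-v}}{(w-v)!}\sum_{j\ge0}a_-^{(v+j)/2}J^-_{v+j}\cdot a_+^{-(w+j)/2}J^+_{w+j},$$
plus a difference of two products of sums over $j\ge0$. Above the thresholds, \eqref{e-debye} gives $0<J^\pm_{i+j}\le2J^\pm_ie^{-j/(3b)}$, while $|\log\gamma|=o(1/b)$. Hence both products are $O(b^2(J_v^-)^2(J_w^+)^2)$, and their sum over $H$ is $O(N^{-0.6})$.

To bound $\tilde q$, choose $\vartheta=\frac12(\theta+\log a_-)$ and $\vartheta=\frac12(\theta-\log a_+)$ in \eqref{e-debye}. For $i$ above the respective threshold and $N$ large, this gives
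\begin{align*}
a_-^{i/2}J^-_i&\le1.1\,J_u(2N)\,e^{-\theta(i-u)/2-yr_+},\\
a_+^{-i/2}J^+_i&\le1.1\,J_u(2N)\,e^{-\theta(i-u)/2-yr_-}.
\end{align*}
Summing over $j$ yields $\tilde q\le2q$.

Finally let $y\le2h$ and $|i-u-N(a_\pm-1)|\le2b\LL^{1/4}$. The minimizer in \eqref{e-debye} solves $\cosh\vartheta=i/(2N\sqrt{a_\pm})$. It differs from our choice by
$$O(y+b^2\LL^{1/4}/N)=O(N^{-1/3}\LL^{-5/12}).$$
The exponent has second derivative $O(N\theta)$ there, so it exceeds its minimum by $O(\LL^{-1/2})$. Thus the two bounds, without the factor $1.1$, are asymptotic equalities in this range. The terms with $j>b\LL^{1/4}$ contribute $o(q)$, and hence $\tilde q\sim q$ on $H_0$.
\end{proof}

\subsection{The Sliding Window}
For $0\le x\le1$ put
$$Z(1+x)=L\big([0,1)\times[0,1+x)\big),\qquad Z(1-x)=L\big([0,1)\times[x,1)\big).$$
This process has the same law as $\lambda_1$, apart from the values at jump times. Indeed, given $\lambda(a)$ for all $a\ge1$, the growth of $\lambda$ on $[0,1]$ is described by a uniform standard tableau of shape $\lambda(1)$ and independent uniform jump times. Adding the points of $[0,1)^2$ from the top downwards replaces this tableau by its evacuation \cite[Appendix 1]{EC2} and reflects the times. Both operations preserve the law.

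Monotone curves through longest chains for $Z(1+x)$ and $Z(1-x)$ must meet. Exchanging their tails gives
\begin{equation}\label{e-quad}
X(x)+X(0)\ge Z(1+x)+Z(1-x).
\end{equation}
If longest chains for $X(x)$ and $X(0)$ share a point, exchanging tails at that point shows that equality holds.

\begin{lem}\label{l-block}
For $y=h$ and for $y=2h$, we have $\PP(\max_{[0,y]}X\ge u)\sim e^{-c}y$.
\end{lem}

\begin{proof}
Let $A$ be the set of paths $z$ on $[a_-,a_+]$ with
$$\max_{0\le x\le y}\big(z(1+x)+z(1-x)-z(1)\big)\ge u.$$
We also write $H$ and $H_0$ for the sets of paths with endpoints in $H$ and $H_0$.

\emph{Step 1: from $X$ to $\lambda_1$.} By \eqref{e-quad}, $Z\in A$ implies $\max_{[0,y]}X\ge u$. Conversely, suppose that \eqref{e-reg} holds and $X(x)\ge u$ for some $x\le y$. Lemma \ref{l-reg}(b) shows that $Z\in H$ and $X(0)\ge2N+0.95\,\zeta N^{1/3}$. By \eqref{e-BK}, outside a negligible event the longest chains for $X(0)$ and $X(x)$ share a point, and then $Z\in A$. So the required probability is $\PP(\lambda_1\in A\cap H)$, up to a negligible error.

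\emph{Step 2: from $\lambda_1$ to $Q$.} Given $\lambda(a_-)$ and $\lambda(a_+)$, the growth in between is described by a uniform skew tableau and uniform jump times. If we also condition on all rows but the first, then $\lambda_1$ is a free bridge conditioned to stay weakly above $\lambda_2$.

Outside a negligible event, we have for all $a\in[a_-,a_+]$
$$\lambda_1(a)\le N(1+a)+1.1\,\zeta N^{1/3},\qquad\lambda_2(a)\le N(1+a)+0.9\,\zeta N^{1/3}.$$
The first bound follows from \eqref{e-crude}. If it holds and the second fails, then Greene's theorem \cite[Appendix 1]{EC2} gives two disjoint chains of total size $\lambda_1(a)+\lambda_2(a)$. Each realizes $\mathcal U(0.7)$, so \eqref{e-BK} applies.

Under these bounds the bridge has $O(Nh)$ jumps. By the Dvoretzky--Kiefer--Wolfowitz inequality, a free bridge strays $0.05\,\zeta N^{1/3}$ from its linear interpolation with probability at most $2\exp(-\LL^{11/6}/C)$. On $H$, the conditioning on $\lambda_2$ therefore has a negligible effect. Lemma \ref{l-two} now gives
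\begin{equation}\label{e-PQ}
\PP(\lambda_1\in A\cap H)=(1+o(1))\,Q(A)+O\big(Q(A\setminus H_0)\big)+o(p).
\end{equation}

To bound the middle term, put
$$U=\sup_{x\le y}|z(1+x)-z(1)-Nx|+\sup_{x\le y}|z(1)-z(1-x)-Nx|.$$
Doob's inequality and \eqref{e-p} give $\EE e^{2\theta U}\le\exp(O(\LL^{1/6}))$. On $A$ we have $z(1)\ge u-U$. On $A\setminus H_0$, one of $U$ and $z(1)-u$ must in addition exceed $\frac12b\LL^{1/4}$. Hence
$$Q(A\setminus H_0)\le p\,e^{-\theta b\LL^{1/4}/2}\big(1+\EE e^{2\theta U}\big)=o(p).$$

\emph{Step 3: evaluating $Q(A)$.} The process $S(x)=z(1+x)+z(1-x)-2z(1)$ is a simple random walk stepping up at rate $r_-$ and down at rate $r_+$. Let $S^*$ be its maximum on $[0,y]$. Summing over $z(1)$ gives $Q(A)=p\,\EE e^{\theta S^*}$.

The process $e^{\theta S}$ is a martingale, and tilting by it exchanges the two rates. If $\tilde\PP$ is the tilted law, optional stopping gives $e^{\theta j}\PP(S^*\ge j)=\tilde\PP(S^*\ge j)$. Therefore
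$$\EE e^{\theta S^*}=1+(1-e^{-\theta})\,\tilde\EE S^*
=1+(1-e^{-\theta})\big((r_+-r_-)y+O(\sqrt{Ny})\big)\sim N\theta^2y,$$
since $N\theta^2y\to\infty$. By \eqref{e-p}, $Q(A)\sim e^{-c}y$ and $p=o(y)$. The lemma follows from \eqref{e-PQ}.
\end{proof}

\begin{lem}\label{l-long}
Let $W=\lfloor\LL^3\rfloor h$. Then $\PP(\max_{[0,W]}X\ge u)\sim e^{-c}W$.
\end{lem}

\begin{proof}
Let $A_i$ be the event that $X$ reaches $u$ on $[ih,(i+1)h]$. By Lemma \ref{l-block} and Bonferroni's inequalities, it suffices to show that $\sum_{i<j}\PP(A_i\cap A_j)=o(W)$. For neighbors, the two cases of Lemma \ref{l-block} give
$$\PP(A_i\cap A_{i+1})=2\PP(A_0)-\PP(A_0\cup A_1)=o(h).$$

For the other pairs, Lemma \ref{l-reg}(b) moves the two exceedances to a grid of mesh $N^{-1/3}\LL^{-3}$ at a cost of $o(b)$. There are $\LL^{O(1)}$ pairs of grid points. By stationarity, it is enough to prove
\begin{equation}\label{e-pair}
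\PP\big(X(0)\ge u-b,\ X(y)\ge u-b\big)\le Cp\exp(-\LL^{1/6}/C)\qquad(h/2\le y\le2W).
\end{equation}
By \eqref{e-BK} we may assume equality in \eqref{e-quad}, so that $Z(1+y)+Z(1-y)\ge2u-2b$.

Suppose first that $y\le N^{-1/3}$. Outside $\mathcal U(1.04)$, this inequality forces $Z\in H$. By Lemma \ref{l-two}, up to a negligible error its probability is at most
\begin{align*}
2Q\big(2z(1)+S(y)\ge2u-2b\big)&\le Cp\,\EE e^{\theta S(y)/2}\\
&=Cp\,e^{-2Ny(\cosh(\theta/2)-1)}\le Cp\,e^{-N\theta^2y/4}.
\end{align*}
This gives \eqref{e-pair} by \eqref{e-p}.

If $y>N^{-1/3}$, then $Z(a)\ge u-b+N(a-1)$ for one of $a=1\pm y$. Put $t=N\sqrt a$. Since $N(1+a)-2t\sim Ny^2/4$, we get $Z(a)\ge2t+(\zeta+\frac15)t^{1/3}$. By \eqref{e-tail}, this has probability at most $Cp\,e^{-2\sqrt\zeta/5}$, which again gives \eqref{e-pair}.
\end{proof}

\subsection{Proof of Proposition \ref{p-loops}}
Place intervals $I_1,I_2,\dots$ of length $W$ along $[2\omega,\frac12-2\omega]$, with gaps of length $3\omega$. The part of $[-\omega,\frac12+\omega]$ that they miss is covered by $o(1/h)$ intervals of length $h$. By Lemma \ref{l-block}, with probability tending to $1$ we have $X<u$ on that part.

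Define $\tilde X(y)$ like $X(y)$, but using only points with levels within $\omega$ of $y$. The maxima of $\tilde X$ over the intervals $I_j$ are independent. Under \eqref{e-reg}, Lemma \ref{l-reg}(a) gives $\tilde X(y)=X(y)$ whenever $X(y)\ge2N$. Since Lemma \ref{l-long} holds for every $c$, the points
$$\Big(\min I_j,\ \frac{\max_{I_j}X-u_N}{b}\Big)$$
converge in distribution to the Poisson process $\{(s_i,\xi_i)\}$, on every set $[0,\frac12]\times(c,\infty]$. By Skorokhod's theorem we may assume that they converge almost surely.

Let $D$ be the diagram having the points of $\Pi$ with $0\le x<1$ and $0<y-x<\frac12$ as lifts. It consists of a Poisson number, of mean $N^2/2$, of independent uniform chords. We first check (a)--(c) for $D$.

The map $\sigma$ increases $x+y$ by $1$. So in a rectangle of span less than $1$, the lifts of $D$ form a Poisson process of intensity $N^2$, restricted to $0<y-x<1$. Consequently, with probability tending to $1$, the upper bound in \eqref{e-reg} holds for these lifts in all rectangles of span at most $\frac23$. Given a loop of size at least $2N$ and two of its points, cut one period of a curve through it into at most four such pieces, with both points among the cuts. The argument for \eqref{e-defect} shows that their levels differ by at most $\omega$.

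Suppose that a loop of size at least $u$ has levels on both sides of $\frac12$. Then its polygonal curve stays within $\omega$ of level $\frac12$. Cut it along the lines $x+y=\frac12+\frac{2j}3$, $0\le j\le3$. One of the three pieces realizes $\mathcal U(\frac14)$ for one of three fixed squares of side $\frac13$. By \eqref{e-crude}, the probability of this tends to $0$.

After applying $\sigma$ if necessary, every other loop has all levels below $\frac12$. Shifted cyclically so that its first coordinates lie in $[0,1)$, it is a chain of $\Pi$ in a window $[0,1)\times[y,y+1)$. If its size is at least $u$, its levels are within $\omega$ of $y$. Conversely, if $y\in I_j$ and $X(y)\ge2N$, a longest chain in the window has levels in $(0,\frac12)$, and so is a loop of $D$. Thus the long loops of $D$ have levels $s_i+o(1)$ or $1-s_i+o(1)$, and the largest one near $s_i$ has size $u_N+(\xi_i+o(1))b$. This gives (a) and (b). Lemma \ref{l-reg}(a) gives (c), with $2\eta N-o(N)$ in place of $\eta N/2$.

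It remains to fix the number of chords. Carry out the above with $N'=(2n+2n^{0.55})^{1/2}$ in place of $N=\sqrt{2n}$. Then $u_{N'}-u_N=O(n^{0.05})=o(b)$ and $b_{N'}\sim b_N$. With probability tending to $1$, the diagram has between $n$ and $n+2n^{0.55}$ chords. Delete a uniformly random set of surplus chords. What remains induces a uniform matching on $[2n]$.

Deletion creates no loops. In expectation it removes only $O(n^{0.05})=o(b)$ points from each of the $k$ longest loops just found. Finally, moving the $j$th endpoint to $j/2n$ preserves all loops, and with probability tending to $1$ it changes all coordinates by $o(1)$. Hence (a)--(c) hold for $M_n$. \qed

\subsection{Proofs of Theorems \ref{t-main} and \ref{t-exact}}
Almost surely $1,s_1,s_2,\dots$ are linearly independent over $\QQ$. Choose a rational $c<3\xi_*-2\xi_1-1$, and let $k$ be the number of $\xi_i>c$. By the last assertion of Proposition \ref{p-dual},
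$$\Lambda=\Lambda(\xi_1,\dots,\xi_k).$$
In particular, the supremum in \eqref{e-Lambda} is attained.

Put $K=\lceil(u_N+cb)/2\rceil$ and take $\eta$ small. By Proposition \ref{p-loops}, the hypotheses of Theorem \ref{t-color} hold for $M_n$ with probability tending to $1$. Indeed, (a) gives (i). Condition (ii) follows from (b) and (c), since $0<\ell_i-2K=O(b)=o(N)$. Condition (iii) follows from (b), since $3\ell_*-2\max_i\ell_i-2K\ge b/2\to\infty$.

Admissible measures have mass $1$, so (b) gives
$$|\Lambda(\boldsymbol\ell)-u_N-b\Lambda|\le\eta b.$$
As $\eta$ can be arbitrarily small, \eqref{e-exact} proves the convergence in Theorem \ref{t-main}. Formula \eqref{e-two-terms} follows from $\zeta\sim\frac14(\log n)^{2/3}$. Also \eqref{e-exact} gives $\chi(M_n)-\chi_f(M_n)\le k$, and $k$ does not depend on $n$.

For the algorithm, observe that the coloring in the proof of \eqref{e-upper} uses only $K$ and a finite \emph{template}, consisting of the bands and the model diagrams. The long loops have levels $s_i+o(1)$, and the models have well separated endpoints. So a small perturbation makes the template rational without harming the construction.

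Given a template and $K$, the construction consists of longest chain computations, shortest path computations, and one integer program of fixed dimension, which is solved by Lenstra's algorithm \cite{Lenstra}. For large $n$ it takes at most $n^C$ steps, where $C$ does not depend on the template. Now fix an enumeration of all rational templates. Run the construction for at most $n^C$ steps with each of the first $\lceil\log n\rceil$ templates and each $K\le n$. Return the best proper coloring found, or the trivial coloring if there is none. The index of a suitable template depends only on the Poisson process, so the output is optimal with probability tending to $1$. This proves Theorem \ref{t-exact}. \qed

\begin{proof}[Proof of Corollary \ref{c-main}(3)]
With probability tending to $1$ we have $\ell(M_n)=\ell_1$. If $s_1>\frac13$, then $\Lambda(\boldsymbol\ell)=\ell_1$, and \eqref{e-exact} and Proposition \ref{p-height}(b) give $\chi(M_n)=\lceil\ell_1/2\rceil$. If $s_1<\frac13$, an admissible measure has $\mu_1\le\frac23$. Then $\Lambda<\xi_1$, and $\chi(M_n)$ falls short of $\ell_1/2$ by a positive multiple of $b$. Since $s_1$ is uniform on $(0,\frac12)$, the first case has probability $\frac13$.
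\end{proof}

We have not found a closed formula for the distribution function of $\Lambda$. Theorem \ref{t-color} applies to any diagram, including the bilaterally symmetric matchings counted in \cite{Xin}, but their long loops obey different statistics. What replaces \eqref{e-two-terms} for them?

\end{document}
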